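\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsfonts,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\suchthat}{\ : \ }
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\D}{\Delta}
\newcommand{\Dv}{\D^\vee}

\begin{document}

\title[Affine structures which are not metric limits]{Integral affine
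structures on spheres which are not metric limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture that the affine structures of Haase and Zharkov
describe the metric collapse of toric Calabi-Yau families, even if the
discriminant is allowed to move. It fails for the double octic at all
polarizations, for the quintic at some polarizations with the standard
discriminant graph, and likewise in all higher dimensions.
\end{abstract}

\maketitle

\section{Introduction} \noindent
Our counterexamples come from the following data. Let $n\ge3$, and let
$w_0,\dots,w_{n+1}$ be pairwise coprime positive integers, each of which
divides their sum $d$. Consider the lattice and the reflexive simplex
$$M=\{m\in\Z^{n+2}\suchthat \textstyle\sum w_im_i=0\},\qquad
\D=\{m\in M_\R\suchthat m_i\ge-1\text{ for all }i\}.$$
A pair of {\em polarizations} consists of functions $\omega:\D_\Z\to\R$ and
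$\nu:\Dv_\Z\to\R$ on the lattice points of $\D$ and of its dual, which vanish
at the origin and induce central subdivisions. Write $S$ and $T$ for the
resulting subdivisions of the two boundaries. An integral $\omega$ defines
Calabi-Yau hypersurfaces
\begin{equation}\label{eq:family}
X_t=\Big\{\sum_{m\in\D_\Z}t^{\omega(m)}\prod_i x_i^{m_i+1}=0\Big\}
\subset\PP(w_0,\dots,w_{n+1}).
\end{equation}
They miss the singular points of the ambient space, so $L=\mathcal O(1)$ is a
line bundle on them. We scale $\nu$ so that the K\"ahler class it defines on
$X_t$ is $c_1(L)$.

To such data, and more generally to a nef-partition, Haase and Zharkov
\cite{HZ1,HZ3} attach a sphere $\Sigma$, a discriminant $D\subset\Sigma$ of
codimension 2, and two dual affine structures on $\Sigma\setminus D$ (see also
\cite{GrossBB}). They conjecture that these structures appear when the
Ricci-flat metrics on $X_t$ collapse in the manner predicted by Gross-Wilson
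\cite{GW} and Kontsevich-Soibelman \cite{KS1}. For the quintic, with the
standard triangulation of the 2-faces of $\D$, the discriminant is the
trivalent graph of Gross \cite{GrossTMS} and Ruan \cite{Ruan}. The same graphs
underlie the conjectures of \cite{Morrison,MP}.

We show that the conjecture is false, and that moving the discriminant does
not repair it. If some weight equals $d/2$, then no sequence of smooth
hypersurfaces of degree $d$ has a limit with this discriminant and this
holonomy, whatever $\omega$ and $\nu$ are (Theorem~\ref{thm:double}). This
covers the threefolds $X_8\subset\PP(1,1,1,1,4)$ and
$X_{10}\subset\PP(1,1,1,2,5)$, and the double covers of $\PP^n$. For
hypersurfaces in $\PP^{n+1}$ the conjecture fails once a suitable $\omega$ is
pushed far enough in one direction, although $S$ and $D$ stay the same
(Theorem~\ref{thm:quintic}). In particular it fails for families of quintics
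whose predicted discriminant is the Gross-Ruan graph.

The closest earlier result is due to Andreasson and Hultgren \cite{AH}. They
found polytopes for which the real Monge-Amp\`ere equation has no solution
compatible with the toric charts. That obstruction already occurs for curves
and surfaces, and it does not address affine structures obtained by sliding
the singularities out of those charts, as in \cite{KS2}. Ours is insensitive
to the position of the discriminant, and it needs $n\ge3$. In the positive
direction, the metric is now known to be asymptotically semi-flat on almost all
of the volume, by \cite{LiFermat,HJMM} for symmetric families and by
\cite{BL,Li26} in general. Those theorems do not identify the discriminant of
a general family.

We borrow three ideas. That a covering involution should reflect the base is
due to Auroux \cite{Auroux} (see \cite{AE} for K3 surfaces). Permutation
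symmetry was first used to control the collapse in \cite{LiFermat}. Our
families of quintics are suggested by the long necks of \cite{SZ}.

\section{The model}
\subsection{The discriminant}
We recall the construction of \cite{HZ3} for our simplices. Let $\tau_i$ be
the vertex of $\Dv$ with $\<m,\tau_i\>=-m_i$. For a set $I$ of indices let
$\tau_I$ be the face spanned by the $\tau_i$, $i\in I$, and let $\D_I$ be the
dual face of $\D$. The cells of $\Sigma$ are the products $\sigma\times\tau$
with $\sigma\in S$, $\tau\in T$ and $\<\sigma,\tau\>=1$. A point $z\in\Sigma$
lies in an open simplex of the barycentric subdivision, which corresponds to a
chain of such pairs. Let $(\sigma_z,\tau_z)$ be the smallest pair in the chain.
The charts and the discriminant are
\begin{gather*}
U_m=\{z\suchthat\sigma_z=m\},\qquad V_i=\{z\suchthat\tau_z=\tau_i\},\\
D=\{z\suchthat\dim\sigma_z\ge1,\ \dim\tau_z\ge1\},
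\end{gather*}
where $m$ runs over the vertices of $S$. The charts are open and connected.

Because the weights are pairwise coprime, the $\tau_I$ with $|I|\le n$ are
unimodular, hence they are cells of $T$. Every other cell of $T$ meets the
interior of a facet of $\Dv$ and is paired only with a vertex of $\D$. So the
$U_m$ and the $V_i$ cover $\Sigma\setminus D$, and $D$ is the disjoint union
of the non-empty strata
$$D_I=\{z\in D\suchthat \tau_z=\tau_I\},\qquad 2\le|I|\le n.$$
The closure of $D_I$ is the union of the $D_J$ with $J\supseteq I$.

We need the affine structure which belongs to the K\"ahler class. Put
$$E=\{p\in\R^{n+2}\suchthat\textstyle\sum w_ip_i=1\},\qquad
E_I=\{p\in E\suchthat p_i=0\text{ for }i\in I\},$$
and let $e_0,\dots,e_{n+1}$ be the standard basis of $\R^{n+2}$. The chart
$V_i$ takes values in $E_i$, and $U_m$ takes values in $E/\R m$. If the two
meet, then $m_i=-1$ and the transition map is the projection. These maps
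define a flat bundle $\cE$ of affine spaces on $\Sigma\setminus D$. They
preserve integral points, so $\cE$ has integral points and its linear part
has a lattice.

By a {\em punctured neighborhood} of $z\in D$ we mean $W\setminus D$ for a
small connected neighborhood $W$ of $z$. It is connected, since $D$ has
codimension 2.

\begin{lemma}\label{lemma:stalks}
The flat sections of $\cE$ on a punctured neighborhood of $z\in D_I$ are
exactly the points of $E_I$. For $i,j\in I$ the formula $h_{ij}=p_i-p_j$
defines a flat affine function on $\cE$ there. The strata $D_{ij}$ are
connected.
\end{lemma}

\begin{proof}
The charts which come close to $z$ are the $V_i$ with $i\in I$ and the $U_m$
with $m\in\sigma_z\subseteq\D_I$. The transition maps between them respect the
points of $E_I$ and the functions $h_{ij}$. For $i,j\in I$ and an edge
$[m,m']$ of $\sigma_z$ there are loops arbitrarily close to $z$ which pass
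through $V_i,U_m,V_j,U_{m'}$. Their holonomy on $E_i$ is
\begin{equation}\label{eq:holonomy}
p\mapsto p+p_j(m-m').
\end{equation}
These maps generate the local holonomy, and their common fixed set is $E_I$.

Every point of $D_{ij}$ is joined inside $D_{ij}$ to the barycenter of a cell
$\sigma\times\tau_{ij}$ with $\dim\sigma\ge1$, and so to one with $\sigma$
maximal in $\D_{ij}$. The maximal cells of $\D_{ij}$ are connected through
cells of dimension $n-2\ge1$.
\end{proof}

\subsection{Symmetries}
A {\em symmetry} is a homeomorphism $r$ of the pair $(\Sigma,D)$ together with
a lift to the flat affine bundle $\cE$ whose linear part preserves the
lattice. It need not respect the cells.

\begin{proposition}\label{prop:rigid}
A symmetry $r$ determines a permutation $\pi$ of the indices such that
$r(D_I)=D_{\pi(I)}$ and $w_{\pi(i)}=w_i$. If $\pi$ is the identity, then $r$
preserves the flat volume forms on $\cE$.
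\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:stalks} the number $|I|$ can be read off from the space of
local flat sections. Hence $r$ permutes the connected sets $D_{ij}$. Two
distinct pairs of indices intersect if and only if the closures of their strata
share a point with $|I|=3$. As $n\ge3$, the largest families of pairwise
intersecting pairs are those with a common index. This gives $\pi$, and the
closure relations give $r(D_I)=D_{\pi(I)}$.

On flat sections $r$ induces an affine isomorphism
$E_{ij}\to E_{\pi(i)\pi(j)}$. It is locally constant along $D_{ij}$, hence
constant, and it sends $E_{ijl}$ to $E_{\pi(i)\pi(j)\pi(l)}$. The $n$
hyperplanes $E_{ijl}$ bound a simplex in $E_{ij}$ with vertices $e_l/w_l$, so
$e_l/w_l$ goes to $e_{\pi(l)}/w_{\pi(l)}$. The edge from $e_l/w_l$ to
$e_{l'}/w_{l'}$ has lattice length $1/(w_lw_{l'})$. Thus $\pi$ preserves all
products of two weights, and therefore the weights.

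Let $\pi$ be the identity, so that $r$ is the identity on every $E_{ij}$. Take
a basis of the direction space of $E_{ijl}$, one more vector along $E_{ij}$,
and one more along $E_{il}$. Near a point of $D_{ijl}$ the holonomy
\eqref{eq:holonomy} changes these vectors only by directions of $E_{ijl}$, and
fixes those directions. So their wedge product is a flat non-zero $n$-vector on
each punctured neighborhood, and $r$ matches these $n$-vectors. In the chart
$V_i$ they are all the same constant.
\end{proof}

\section{Metric collapse}
\subsection{Limits}
Let $B$ be a compact metric space and $B_0=B\setminus Z$ a connected open dense
subset. Suppose that $B_0$ is an affine $n$-manifold with a parallel lattice
$\Lambda\subset TB_0$ and a Riemannian metric $g$ which, in affine coordinates
$q$, is a Hessian with constant determinant. Then $TB_0$ has complex
coordinates $\zeta=q+\sqrt{-1}\,\theta$ and the semi-flat Ricci-flat metric
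$\sum g_{ij}\,d\zeta_i\,d\bar\zeta_j$.

Let $X_\alpha$ be a sequence of smooth hypersurfaces of degree $d$ which miss
the singular points of the ambient space. Let $\eta_\alpha\in c_1(L)$ be the
Ricci-flat K\"ahler form, $\|\cdot\|$ a Hermitian metric on $L$ with that Chern
form, and $\Omega_\alpha$ a holomorphic volume form. The following spells out
the picture of \cite{GW,KS1}.

\begin{definition}
The $X_\alpha$ {\em collapse} to $B$ if there are numbers $R_\alpha\to\infty$,
open sets $B_\alpha$ exhausting $B_0$, and open embeddings
$$\Psi_\alpha:TB_\alpha\big/\tfrac{2\pi}{R_\alpha}\Lambda\longrightarrow
X_\alpha$$
with two properties. Lifted to $TB_0$, the complex structures and the forms
$\frac{2\pi}{R_\alpha}\eta_\alpha$ converge in $C^2_{\rm loc}$ to the semi-flat
ones. And there are Gromov-Hausdorff approximations
$\rho_\alpha:(X_\alpha,\frac{2\pi}{R_\alpha}\eta_\alpha)\to B$, with errors
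tending to zero, such that $\rho_\alpha\Psi_\alpha$ is the bundle projection.
\end{definition}

Nothing is assumed about singular fibers. We always use the rescaled metrics,
and we pass to subsequences freely. Note that the normalized volume of
$X_\alpha$ induces in the limit a non-zero parallel measure on $B_0$.

Regard $T^*B_0$ as a bundle $\cA$ of affine spaces, and declare the forms
$-dK$ to be flat, where $K$ is any local potential of $g$. The linear part of
$\cA$ has the lattice $\Lambda^*$. We denote the zero section by $p$. In a flat
trivialization $p$ is the Legendre map $dK$, so $\cA$ carries the holonomy of
the dual affine structure. A function $u$ has Hessian $-kg$ exactly if
$du=k(o-p)$ for a flat section $o$.

\begin{definition}
The space $B$ is a {\em displacement} of the model if, for some $(\omega,\nu)$:
\begin{enumerate}
\item[(a)] there is a homeomorphism $(B,Z)\cong(\Sigma,D)$, covered by an
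isomorphism $\cA\cong\cE$ of flat affine bundles whose linear part matches the
lattices;
\item[(b)] the function $h_{ij}(p)$ tends to zero at every point of $D_I$
with $i,j\in I$.
\end{enumerate}
\end{definition}

The structures of \cite{HZ3} are displacements for every choice of the
homeomorphisms used there. Condition (b) says that the discriminant stays in
the hyperplanes fixed by its holonomy. Otherwise it can be anywhere. From now
on $B$ is a displacement, the $X_\alpha$ collapse to it, and we identify
$(B,Z,\cA)$ with $(\Sigma,D,\cE)$.

\subsection{Involutions}

\begin{lemma}\label{lemma:limit}
Automorphisms $\iota_\alpha$ of $X_\alpha$ which preserve $c_1(L)$ converge
along a subsequence to an isometry $r$ of $B$. It is affine on $B_0$ and is a
symmetry. Over a small ball in $B_0$, suitable lifts of $\iota_\alpha$ converge
to $dr$ uniformly in $C^1$. If $\iota_\alpha^*\Omega_\alpha=-\Omega_\alpha$,
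then $r$ reverses the flat volume forms.
\end{lemma}

\begin{proof}
The $\iota_\alpha$ are isometries by the uniqueness of $\eta_\alpha$, so they
subconverge to an isometry $r$. Let $U\subset B_0$ be a small ball such that
$r(U)$ is relatively compact in a ball $U'\subset B_0$. For large $\alpha$ the
map $\Psi_\alpha^{-1}\iota_\alpha\Psi_\alpha$ is defined over $U$ and lifts to
$\tilde\iota_\alpha:TU\to TU'$. Choose the lift so that one point of the zero
section is sent to within $o(1)$ of the zero section.

Isometries between $C^2$-convergent metrics have locally bounded first and
second derivatives. So the lifts subconverge in $C^1_{\rm loc}$ to a
holomorphic isometry whose real part is $r(q)$. A holomorphic map whose real
part does not depend on $\theta$ is affine, with a real linear part $A$. Hence
$r$ is affine, preserves $g$, and the limit is $dr$. The lift
$\tilde\iota_\alpha$ is equivariant with respect to a homomorphism $A_\alpha$
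of the lattices, and $C^1$-convergence gives $A_\alpha\to A$. Thus
$A_\alpha=A$ for large $\alpha$. In particular the convergence is uniform in
$\theta$, and $A$ is integral. The same applies to $r^{-1}$.

If $r$ or $r^{-1}$ sent a point of $Z$ into $B_0$, the local holonomy at that
point would be trivial, contrary to Lemma~\ref{lemma:stalks}. So $r$ is a
symmetry. Finally the parallel forms $\Omega_\alpha$, scaled to unit length,
subconverge on $TB_0$ to a form which is locally a non-zero constant times
$d\zeta_1\wedge\dots\wedge d\zeta_n$. This gives the last assertion.
\end{proof}

For the rest of this subsection, $\iota_\alpha$ is an involution which
preserves $c_1(L)$ and satisfies $\iota_\alpha^*\Omega_\alpha=-\Omega_\alpha$.
We also fix $k\ge1$ and sections $f_\alpha$ of $L^k$ whose divisors are reduced
and pointwise fixed by $\iota_\alpha$. The fixed set of $r$ in $B_0$ is locally
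a proper affine subspace. Where it is a hyperplane we call it a {\em mirror}.

\begin{lemma}\label{lemma:section}
Put $u_\alpha=R_\alpha^{-1}\log\|f_\alpha\|$. Along a subsequence, $du_\alpha$
converges locally uniformly over $B_0\setminus\Fix(r)$ to $k(o-p)$, where $o$
is a flat section of $\cA$. If $o^+$ and $o^-$ are its values on the two sides
of a mirror with primitive conormal $\gamma\in\Lambda^*$, then
$$k(o^+-o^-)\in\{0,\pm\gamma,\pm2\gamma\}.$$
\end{lemma}

\begin{proof}
By the Poincar\'e-Lelong formula, the Laplacian of $u_\alpha$ is a positive
measure minus a constant which depends only on $n$ and $k$. Its integral is
zero, so its total variation is bounded by a constant times the volume. On a
compact manifold of non-negative Ricci curvature, the gradient of the Green
function has $L^1$-norm at most a dimensional constant times the diameter, by
the heat kernel estimates of \cite{LY}. Hence the average of $|du_\alpha|$
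over $X_\alpha$ is bounded.

Over a compact subset of $B_0\setminus\Fix(r)$ the involution $\iota_\alpha$
has no fixed points for large $\alpha$. So $f_\alpha$ has no zeros there, and
$u_\alpha$ has constant Laplacian. By interior estimates on $TB_0$ the forms
$du_\alpha$ subconverge locally uniformly. The limit is locally $du$, and $u$
does not depend on $\theta$ because the periods shrink to zero. The
Poincar\'e-Lelong formula becomes $\operatorname{Hess}u=-kg$. This defines $o$.

Take a short segment across the mirror, and the cylinder over it whose circles
have class $\lambda\in\Lambda$. Apply Stokes' theorem to the connection form of
$L^k$ in the frame $f_\alpha$. It shows that, for large $\alpha$, the
intersection number of the cylinder with the divisor of $f_\alpha$ is
$\pm\<k(o^+-o^-),\lambda\>$.

We compute this number from the fixed locus. Near the mirror, $A$ is a
reflection. Every fixed point of $\iota_\alpha$ is the image of a fixed point
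of a lift which is itself an involution. Two such lifts differ by a deck
translation from $\ker(1+A)\cap\Lambda\cong\Z$. Conjugation by deck
translations changes a lift by any element of $(1-A)\Lambda$, and this group
contains twice the former. So there are at most two conjugacy classes, and each
has a representative which is uniformly $C^1$-close to $dr$. The fixed set of
such an involution is a $C^1$-small graph over the tangent bundle of the
mirror, invariant under $\Lambda\cap\gamma^\perp$. Its image has intersection
number $\pm\<\gamma,\lambda\>$ with the cylinder. The divisor of $f_\alpha$ is
a union of such sheets, each with multiplicity one.
\end{proof}

\begin{proposition}\label{prop:reflection}
The permutation of $r$ is a transposition $(a\,b)$ with $w_a=w_b=1$. For every
$j\ne a,b$ the following hold.
\begin{enumerate}
\item Near $D_{aj}$ we have $o=e_b$, and near $D_{bj}$ we have $o=e_a$.
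\item Every $z\in D_{abj}$ is fixed by $r$. Let $W$ be a small connected
invariant neighborhood of $z$, and let $O$ be a component of
$W\setminus(Z\cup\Fix(r))$ which contains a punctured neighborhood of a point
of $D_{aj}$. Then $O$ and $r(O)$ are adjacent along a mirror, and $h_{bj}(o)$
equals $1$ on $O$ and $0$ on $r(O)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:limit} and Proposition~\ref{prop:rigid}, $\pi$ is a
non-trivial involution. Let $b=\pi(a)\ne a$. For distinct $j,l\ne a,b$, neither
$\{a,j\}$ nor $\{a,j,l\}$ is invariant under $\pi$. So $r$ has no fixed points
on $D_{aj}$ or $D_{ajl}$, and $o$ is defined on punctured neighborhoods of all
their points. By Lemma~\ref{lemma:stalks} it is a constant $o_{aj}\in E_{aj}$
along $D_{aj}$, and a point of $D_{ajl}$ shows that $o_{aj}=o_{al}$. All
coordinates of this common value vanish except the $b$-th. Thus
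$$o_{aj}=e_b/w_b .$$
If $\pi$ moved some $c\ne a,b$, then $o_{ac}$ would be proportional both to
$e_b$ and to $e_{\pi(c)}$. Hence $\pi=(a\,b)$. The weights $w_a,w_b$ are equal
and coprime, so they are $1$. This proves (1).

If $z\in D_{abj}$ were not fixed, the same argument would give $e_a=e_b$. The
function $h_{bj}(o)$ is locally constant on $W\setminus(Z\cup\Fix(r))$, and (1)
gives its values on $O$ and $r(O)$. In particular $O\ne r(O)$. A general path
from $O$ to $r(O)$ in the connected manifold $W\setminus Z$ avoids the fixed
components of codimension at least 2. So it leaves $O$ through a mirror, and
on the other side of this mirror lies $r(O)$.
\end{proof}

\subsection{Double covers}

\begin{theorem}\label{thm:double}
Let $n\ge3$ and $w_{n+1}=d/2$. Then no sequence of smooth hypersurfaces of
degree $d$ collapses to a displacement of the model, for any pair of
polarizations. This remains true without condition {\rm(b)}.
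\end{theorem}

\begin{proof}
Write the equation of $X_\alpha$ as $x_{n+1}^2+F_1x_{n+1}+F_2=0$. The covering
involution $x_{n+1}\mapsto-x_{n+1}-F_1$ preserves $L$ and changes the sign of
$\Omega_\alpha$. It fixes the reduced divisor of $f_\alpha=2x_{n+1}+F_1$, which
is a section of $L^k$ with $k=d/2\ge n+1$.

Consider the mirror of Proposition~\ref{prop:reflection}. The values $o^+$ and
$o^-$ are parallel transports of $e_b$ and $e_a$, so they are integral points
of $\cE$. They are distinct, because $h_{bj}$ separates them. Hence
$k(o^+-o^-)$ is a non-zero element of $k\Lambda^*$. Since $k>2$, this
contradicts Lemma~\ref{lemma:section}. Condition (b) has not been used so far.
\end{proof}

\section{Hypersurfaces in projective space}
\subsection{A long neck}
Now let all weights be $1$. A general hypersurface has no involution, and the
obstruction will come from the distribution of volume. Let $G$ be the group of
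permutations of $x_1,\dots,x_{n+1}$. Fix a $G$-invariant integral polarization
$\omega_0$, positive away from the origin, whose subdivision $S$ has two
properties.
\begin{enumerate}
\item[(i)] No vertex of $S$ lies in the interior of a facet of $\D$. That is,
no vertex has the form $e_i-e_j$.
\item[(ii)] Every cell of $S$ lies on one side of the hyperplane $m_0=0$.
\end{enumerate}
By (ii), all the polarizations
$$\omega_N(m)=\omega_0(m)+N\max(0,-m_0),\qquad N=0,1,2,\dots,$$
induce the same $S$. So they have the same $\Sigma$, $D$ and $\cE$.

\begin{theorem}\label{thm:quintic}
Let $n\ge3$ and let $N$ be sufficiently large. Suppose that the family
\eqref{eq:family} of $\omega_N$ has smooth general fiber. Then no sequence
$X_{t_\alpha}$ with $t_\alpha\to0$ collapses to a displacement of the model.
\end{theorem}

\begin{example}
Take integers $c_1\gg c_2\gg1$. On the lattice points of the faces of
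codimension 2 put
$$\omega_0(m)=c_1+c_2\max(0,-m_0)+\textstyle\sum m_i^2,$$
and give the points $e_i-e_j$ a much larger value. Then (i) and (ii) hold. For
$n=3$ every 2-face has its standard triangulation, and $D$ is the Gross-Ruan
graph with its $250+50$ vertices.

These properties persist if we make a small general $G$-invariant rational
perturbation and clear denominators. The discriminant of forms does not vanish
identically on $G$-invariant forms, since the Fermat form is smooth. After the
perturbation its monomials have distinct orders in $t$ for all large $N$. So
the general fiber is smooth, and the theorem applies.
\end{example}

The proof takes up this subsection and the next two. In Lemmas
\ref{lemma:skeleton} and~\ref{lemma:slope}, constants and $O(1)$ are
independent of $N$. The polytope
$$P_N=\{y\in\R^{n+2}/\R(1,\dots,1)\suchthat\<m,y\>\le\omega_N(m)
\text{ for all }m\in\D_\Z\}$$
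equals $P_0+[-N,0]e_0$ by (ii). Its projection $P'$ along $e_0$ does not depend
on $N$. Put
$$s=y_0-\max_{i\ge1}y_i,$$
and fix $C_0>\max_{P_0}|s|$. The {\em neck} is the part of $\partial P_N$ where
$-N+C_0\le s\le-C_0$. It projects into $\partial P'$.

Let $X^{\an}$ be the Berkovich space of the family over $\C((t))$, with
$|t|=e^{-1}$. On it we write $y_i=\log|x_i|$. On $X_t$ we put
$\Log_t=(\log|x_i|)_i/R$, where $R=-\log|t|$. Let $\mu$ be the lattice measure
on $\partial P_N$, scaled to total mass one, and let $Q_i$ be the interior of
the projection of $P_N$ along $e_i$.

\begin{lemma}\label{lemma:skeleton}
The map $y$ identifies the essential skeleton of $X^{\an}$ with
$\partial P_N$. The part of $\partial P_N$ which lies over $Q_i$ and faces in
the direction $-e_i$ is the skeleton of a polyannulus in $X^{\an}$, with the
$x_j$, $j\ne i$, as homogeneous coordinates. The image under $\Log_t$ of the
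normalized volume of $X_t$ converges to $\mu$.
\end{lemma}

\begin{proof}
Over the interior of $P_N$ the monomial $x_0\cdots x_{n+1}$ dominates all other
terms of \eqref{eq:family}. So over $Q_i$ the equation has a unique smallest
root $x_i$, which is an analytic function of the other coordinates. Its graph
is the polyannulus. On it the residue form $\Omega$ is, up to sign, the
standard logarithmic form times a function $1+\epsilon$ with $|\epsilon|<1$.

The skeleta of these polyannuli agree over the interiors of the facets, and so
on their overlaps. They cover $\partial P_N$, because every cell of $S$ lies in
a facet of $\D$. We obtain an $n$-sphere in $X^{\an}$ on which the weight
function of $\Omega$ is constant. The model \eqref{eq:family} has a reduced
normal crossing special fiber, so it is log canonical by inversion of
adjunction. Hence the component $x_0=0$ has minimal weight. Its point lies on
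our sphere, so the sphere is contained in the essential skeleton. The latter is
a pseudomanifold, possibly with boundary \cite{NX}, and therefore equals the
sphere.

By \cite{BJ} the normalized volumes converge, in the hybrid topology, to a
measure of Lebesgue type on the maximal faces of the essential skeleton. The
formula for $\Omega$ shows that this measure is $\mu$.
\end{proof}

\subsection{The potential}
We write metrics on $L$ additively, and use $\psi=\log\max_{i\ge1}|x_i|$ as a
reference. We quote two results.

First, by \cite{BFJ} there is a continuous function $\varphi$ on $X^{\an}$,
unique up to a constant, such that $\psi+\varphi$ is semipositive and
$\MA(\psi+\varphi)=(n+2)\mu$. Semipositive means here a uniform limit of maxima
of finitely many metrics $k^{-1}\log|f|+\text{const}$, where $f$ is a section
of $L^k$. Any two semipositive metrics satisfy the comparison principle
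$$\int_{\{\chi<\chi'\}}\MA(\chi')\le\int_{\{\chi<\chi'\}}\MA(\chi).$$

Second, by \cite[Theorem 1.2]{Li25} the Ricci-flat potentials converge to
$\varphi$ in the $C^0$ hybrid topology. Together with
Lemma~\ref{lemma:skeleton} this gives, for a suitable normalization of
$\|\cdot\|$,
\begin{equation}\label{eq:Li}
R^{-1}\log\max_{i\ge1}\|x_i\|+\varphi\circ\Log_t\longrightarrow0
\quad\text{in measure.}
\end{equation}
Here $\varphi$ is extended continuously from $\partial P_N$ in any way.

By uniqueness $\varphi$ is $G$-invariant, so we may restrict it to the chamber
$y_1>\dots>y_{n+1}$ of $\partial P_N$. By (i) the translates of this chamber
have full measure. If the facet with normal $m$ meets the chamber, then
$m_1\ge\dots\ge m_{n+1}$ by $G$-invariance. At least two coordinates of $m$
equal $-1$ by (i), so $m_{n+1}=-1$. Thus the chamber lies in the polyannulus
over $Q=Q_{n+1}$, and on it
$$s=y_0-y_1,\qquad y'=(y_2-y_1,\dots,y_n-y_1)$$
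are integral coordinates. We extend $y'$ to a $G$-invariant map on
$\partial P_N$. The image of $\mu$ under $(s,y')$ has bounded density.

\begin{lemma}\label{lemma:slope}
On the chamber, $\varphi$ is the restriction of a convex function
$\varphi(s,y')$ on $Q$. Put $c=1/(4n+4)$. For large $N$ its slope in $s$ is at
most $-c$ where $s<-N+C_0$, and at least $c$ where $s>-C_0$.
\end{lemma}

\begin{proof}
If $f$ is a section of $L^k$, then $f/x_1^k$ is analytic on the polyannulus, so
$k^{-1}\log|f/x_1^k|$ is convex on $Q$. Moreover $f$ satisfies a monic equation
of degree $n+2$ whose $j$-th coefficient $a_j$ is a form of degree $jk$ in
$x_0,\dots,x_n$. At each point two terms of this equation have the same size.
So $\log|f|$ is piecewise of the form $(\log|a_j|-\log|a_l|)/(j-l)$, and the
slopes of $k^{-1}\log|f/x_1^k|$ are bounded in terms of $n$. Taking maxima and
limits, we find that $\varphi+\psi-\log|x_1|$ is convex on $Q$ with a Lipschitz
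constant independent of $N$. It equals $\varphi$ on the chamber. As $y'$ is
bounded, changing $y'$ changes this function only by $O(1)$.

The line $\R e_0$ meets $\partial P_N$ in two points $z_+$ and $z_-$, with
$s(z_+)=O(1)$ and $s(z_-)=-N+O(1)$. The metric $\psi$ is the pull-back of the
standard one under the finite map $(x_1:\dots:x_{n+1})$ to $\PP^n$. This map
sends every facet whose normal has $m_0\ne0$ to monomial valuations, so it
sends $z_\pm$ to the Gauss point. Hence $\MA(\psi)$ has mass at least $1$ at
each of $z_\pm$.

Write the equation as $x_0v+t^NF=0$, where the form $F(x_1,\dots,x_{n+1})$ does
not depend on $N$, and $v$ has degree $n+1$. Consider the semipositive metrics
$$\chi_+=\max(\log|x_0|,\ \psi-3N),\qquad
\chi_-=\max\big(\tfrac1{n+1}\log|v|,\ \psi-3N\big).$$
For large $N$ we have on $\partial P_N$
\begin{equation}\label{eq:chi}
\chi_+-\psi=s,\qquad \chi_--\psi\le-\frac{s+N}{n+1},
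\end{equation}
and $\chi_--\psi=O(1)$ at $z_-$. Since
$\MA(\frac12\psi+\frac12\chi_\pm)\ge2^{-n}\MA(\psi)$, the comparison principle
shows that the set
\begin{equation}\label{eq:sublevel}
\big\{\varphi-\tfrac12(\chi_\pm-\psi)<
\big(\varphi-\tfrac12(\chi_\pm-\psi)\big)(z_\pm)+1\big\}
\end{equation}
has $\mu$-measure at least $2^{-n}/(n+2)$. On the other hand, the set where
$|s-s(z_\pm)|\le\delta N$ has measure $O(\delta+1/N)$. So for some $\delta>0$
and all large $N$, the set \eqref{eq:sublevel} contains a point $z$ of the
chamber with $|s(z)-s(z_\pm)|\ge\delta N$. By \eqref{eq:chi},
$$\varphi(z)-\varphi(z_\pm)\le-2c\,|s(z)-s(z_\pm)|+O(1).$$
By the Lipschitz bound the same drop occurs, up to $O(1)$, along every line
$y'=\text{const}$ in $Q$, starting from the corresponding end of the neck. For
large $N$ the average rate of this drop is at least $c$. Convexity finishes the
proof.
\end{proof}

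\subsection{The triple strata}
Fix $N$ as in Lemma~\ref{lemma:slope}. We will see that a point of
$D_{0,n,n+1}$ must lie in the neck, and that the neck has no room for it. For
the quintic these points are positive vertices of the graph.

\begin{proof}[Proof of Theorem \ref{thm:quintic}]
Suppose that $X_\alpha=X_{t_\alpha}$ collapses to a displacement $B$. By
\cite{LT} the squared diameter of $(X_t,\eta_t)$ is comparable to $-\log|t|$,
because the skeleton has positive dimension. So after rescaling $B$ we may
assume that $R_\alpha/|\log|t_\alpha||\to1$.

{\em Step 1: the map to the skeleton.}
Truncate $R^{-1}\log|x_i/x_j|$ at $\pm C$, where $C$ exceeds $|y_i-y_j|$ on
$P_N$, and call the result $u$. The form $du\wedge d^cu$ is the pull-back under
$x_i/x_j$ of a form of mass $O(1/R)$ on $\PP^1$. The fibers of $x_i/x_j$ have
degree at most $n+2$. Therefore the average of $|du|^2$ in the rescaled metric
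is bounded. By Rellich's theorem on $TB_0$, the maps $\Log_{t_\alpha}$
subconverge in measure over $B_0$ to a map $\Phi$ of class $W^{1,2}_{\rm loc}$,
which does not depend on $\theta$. By Lemma~\ref{lemma:skeleton}, $\Phi$ takes
values in $\partial P_N$ almost everywhere, and
\begin{equation}\label{eq:dominated}
\Phi_*(\text{the parallel measure of }B_0)\le\mu.
\end{equation}
By Lemma~\ref{lemma:limit} the group $G$ acts on $B$ by symmetries, and $\Phi$
is equivariant.

{\em Step 2: the action on the strata.}
The transposition $(i\,j)\in G$ and the section $x_i-x_j$ satisfy the
hypotheses of Proposition~\ref{prop:reflection}, with $k=1$. So the
homomorphism from $G$ to the permutations of the $n+2$ indices takes
transpositions to transpositions. Suppose that $(1\,2)$ and $(3\,4)$ had the
same image. Then their sections $o$ would agree on an open set, and there
$$\max(\Phi_1,\Phi_2)-\max(\Phi_3,\Phi_4)$$
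would be locally constant. This contradicts \eqref{eq:dominated}, since by (i)
no hyperplane $y_i-y_j=\text{const}$ has positive measure. Every non-trivial
normal subgroup of $G$ contains $(1\,2)(3\,4)$, so the homomorphism is
injective. The images of $(1\,2),(2\,3),\dots$ then form a path of
transpositions. After renumbering the indices of the model, the homomorphism is
the standard inclusion.

{\em Step 3: coordinates near a triple stratum.}
Let $r$ be the symmetry given by $(n\ n{+}1)$, and let $z\in D_{0,n,n+1}$. Take
$W$ and $O$ from Proposition~\ref{prop:reflection} with $(a,b,j)=(n+1,n,0)$.
For $1\le i<n$ the transposition $(i\ n{+}1)$ moves $z$, so we may assume that
it has no fixed points in $W$. By Lemma~\ref{lemma:section} and \eqref{eq:Li},
the limits
$$u_i=\lim R_\alpha^{-1}\log\|x_i-x_{n+1}\|,\qquad i=1,\dots,n,$$
exist on $O$, and $du_i=o_i-p$ with $o_i$ flat. Near $D_{0,n+1}$ we have
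$o_i=e_i$. Hence on $O$ the $o_i$ form an integral affine basis of the
hyperplane $h=0$, where $h=h_{0,n+1}$.

The linear part of $h$ is a parallel primitive vector field $\xi\in\Lambda$ on
$W\setminus Z$. We conclude that
$$\ell=(u_1,\dots,u_n):O\to\R^n/\R(1,\dots,1)$$
is a unimodular affine submersion whose fibers are the lines of $\xi$, and that
$\xi u_i=-h(p)$ for all $i$.

Almost everywhere $\ell=(\max(\Phi_i,\Phi_{n+1}))_{i\le n}$. Outside a union of
hypersurfaces the entries of $\ell$ are distinct, and then they are the $n$
largest of $\Phi_1,\dots,\Phi_{n+1}$. So $y'(\Phi)$ is obtained from $\ell$ by
sorting, and it is constant along the lines of $\xi$. Also \eqref{eq:Li} gives
$\varphi(\Phi)=-\max_iu_i$. Therefore
\begin{equation}\label{eq:moment}
\xi\big(\varphi(\Phi)\big)=h(p).
\end{equation}

{\em Step 4: $\Phi$ maps $O$ into the neck.}
Consider a small box in $O$ on which the order of the entries of $\ell$ is
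constant. Use $y'$ and the parameter $\vartheta$ of the flow of $\xi$ as
coordinates. They are unimodular. On almost every line $y'=\text{const}$ the
function $s(\Phi)$ is continuous, and by \eqref{eq:dominated} it pushes
$d\vartheta$ forward to a measure at most $C_1\,ds$. The constant $C_1$ depends
neither on the box nor on $W$. By condition (b) we may take $W$ so small that
$|h(p)|<c/C_1$ on $W\setminus Z$.

Suppose that on such a line $s(\Phi)$ leaves $[-N+C_0,-C_0]$. Then it stays
outside on an interval of some length $\delta>0$, and on this interval it
varies by at least $\delta/C_1$. By Lemma~\ref{lemma:slope}, $\varphi(\Phi)$
varies by at least $c\delta/C_1$. This contradicts \eqref{eq:moment}. So $\Phi$
lies in the neck, and
\begin{equation}\label{eq:neck}
(\Phi_1,\dots,\Phi_{n+1})\in\partial P'\quad\text{almost everywhere on }O.
\end{equation}

{\em Step 5: the mirror.}
The symmetry $r$ exchanges $D_{0,n+1}$ and $D_{0,n}$, so it exchanges the
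hyperplanes $h_{0,n+1}=0$ and $h_{0,n}=0$ of $\cE$. They are not parallel, so
$dr$ does not fix $\xi$. Thus $\xi$ is transversal to the mirror between $O$
and $r(O)$, and the affine extension of $\ell$ maps this mirror locally
isomorphically to an $(n-1)$-dimensional space.

The polytope $P'$ is $n$-dimensional and has the origin in its interior. So the
compact set $\Gamma$ of those points of $\partial P'$ which have two equal
coordinates has dimension $n-2$. Choose a point of the mirror at which the
entries of $\ell$ are distinct and the resulting $y'$ does not lie in
$y'(\Gamma)$. By \eqref{eq:neck} and compactness, there are a small
$r$-invariant ball $U$ around this point and a number $\delta>0$ such that
$$|\Phi_n-\Phi_{n+1}|\ge\delta$$
almost everywhere on the half-ball $U\cap O$. The function $\Phi_n-\Phi_{n+1}$
is odd under $r$, so the inequality holds almost everywhere on $U$. A function
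of class $W^{1,2}$ on a ball which omits the interval $(-\delta,\delta)$ has
constant sign, and so it cannot be odd. This contradiction proves the theorem.
\end{proof}

\subsection{A look at the true limit}
Our theorems do not contradict the prediction of \cite{GW,KS1} that the limit
is a sphere with a Monge-Amp\`ere metric outside codimension 2. They show that
its singular affine structure need not be the one computed from the polytope.
We have not determined that structure. Nor have we removed the $G$-invariance
from Theorem~\ref{thm:quintic}, although we expect the failure to occur on an
open set of polarizations.

The proofs suggest a role for complete intersections. The two roots $u,v$ of
the equation of a double octic embed it in $\PP(1,1,1,1,4,4)$ by the equations
$u+v=-F_1$ and $uv=F_2$, and there the covering involution is a permutation of
coordinates. Likewise the equation $x_0v+t^NF=0$ becomes toric along the neck
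once $v$ is made a coordinate. It remains open whether the limit can always be
read off from some toric embedding, which would have to depend on the
polarizations.

\end{document}
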